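# The local theta correspondence for supercuspidal representations in every odd residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loke and Ma described the theta correspondence between supercuspidal representations in terms of inducing data, over $p$-adic fields with $p$ large. We give such a description for all type I dual pairs over all non-archimedean local fields of odd residue characteristic, wildly ramified representations included. We also lift semisimple characters for arbitrary irreducible representations, and construct all genuine supercuspidal representations of metaplectic groups for odd $p$.

## 1. Introduction

Let $F$ be a non-archimedean local field of odd residue characteristic $p$. Let $D$ be $F$, a quadratic extension of $F$, or the quaternion division algebra over $F$, with its standard involution. Let $V$ be an $\epsilon$-hermitian space and $V'$ a $(-\epsilon)$-hermitian space over $D$. Their full isometry groups $G,G'$ form a dual pair in $\mathrm{Sp}(W)$, where $W=\mathrm{Hom}_D(V,V')$.

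A hat denotes the pull-back of the metaplectic double cover, and $\omega$ is the Weil representation. The cover splits uniquely over pro-$p$ subgroups, and we use this splitting without comment. Irreducible genuine representations $\pi,\pi'$ *correspond* if $\pi\boxtimes\pi'$ is a quotient of $\omega$. *Supercuspidal* means that the matrix coefficients have compact support.

### 1.1. Previous results

Loke and Ma [LM] describe all corresponding pairs of supercuspidal representations in terms of Yu's data. They assume $\operatorname{char}F=0$ and
$$p\ge\max\{4n+9,\ e_D(2n+4)+2\},$$
where $n=\dim_DV$ and $e_D$ is the absolute ramification index. Related tame results are in [LMS], [P4] and [Z]. Sharper tame exhaustion theorems such as [F] cannot remove the restriction on $p$, since for small $p$ there are supercuspidal representations that are not tame.

For all odd $p$, Pan treated depth zero [P1], depth preservation [P2] and unrefined minimal $K$-types [P3]. Atobe–Gan [AG] and Bakić–Hanzer [BH] describe the correspondence by Langlands parameters, which does not give the inducing data of a wild representation. For metaplectic groups, exhaustive constructions of supercuspidal representations were known in depth zero [HW] and for large $p$ [LM].

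Loke and Ma ask for a description in terms of Stevens' types [LM, Remark 6 after the Main Theorem]. To my knowledge this has remained open. We give one, assuming only that $p$ is odd. The field $F$ may have positive characteristic.

### 1.2. Results

A *datum* for $G$ is a triple $(\Lambda,\beta,\theta)$ consisting of a self-dual semisimple stratum and a self-dual semisimple character $\theta$. Definitions are recalled in §2. A datum gives compact groups $H^1\subset J^1\subset J$, with $\theta$ a character of $H^1$, and a canonical representation $\kappa$ of $J$.

There is an orthogonal decomposition $V=\bigoplus_{s\ge0}V_s$, $\Lambda=\bigoplus\Lambda_s$, with
$$V_0=\ker\beta,\qquad \beta\Lambda_s(t)=\Lambda_s(t-2s)\quad(s>0).$$
We call the numbers $s$ *slopes* and put $V_+=\bigoplus_{s>0}V_s$. The finite reductive group $J/J^1$ factors accordingly as $\mathsf G_0\times\mathsf G_+$.

An *adapted pair* $(w,\Lambda')$ consists of:

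* an element $w\in W$ with $w^*w=\beta$ and $wV_0=0$;
* a lattice function $\Lambda'=\bigoplus_{s\ge0}\Lambda'_s$ on $V'$, where $\Lambda'_s(t)=w\Lambda_s(t+s)$ for $s>0$, and $\Lambda'_0$ is any self-dual lattice function on $V'_0=(wV_+)^\perp$.

Adapted pairs exist exactly when $V'$ contains a copy of $V_\beta$, the space $V_+$ with the form $(v_1,\beta v_2)$.

An adapted pair determines a datum $(\Lambda',\beta',\theta')$ for $G'$, with $\beta'=-ww^*$ (§3). Roughly, $\theta'$ is obtained by extending $\theta$ to the general linear group, inverting it, and transporting it by $w$. Conjugation by $w$ identifies $\mathsf G_+$ with $\mathsf G'_+$. The pair also determines a splitting $\xi$ of the cover over $J\times J'$, and the finite Weil representation $\bar\omega_0$ of $\mathsf G_0\times\mathsf G_0'$ attached to $\Lambda_0,\Lambda_0'$.

**Theorem A.** *Fix a datum for $G$. To each adapted pair is attached a $J\times J'$-submodule $\mathcal X(w,\Lambda')$ of $\omega\circ\xi$, such that:*

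*(a) the $\theta$-isotypic subspace $\omega^\theta$ is the sum of the spaces $\mathcal X(w,\Lambda')$;*

*(b) $\mathcal X(w,\Lambda')\cong(\kappa\boxtimes\kappa')\otimes\mathbb C[\mathsf G_+]\otimes\bar\omega_0$, where $\mathbb C[\mathsf G_+]$ is the two-sided regular representation.*

Say that irreducible representations $\rho=\rho_0\boxtimes\rho_+$ of $J/J^1$ and $\rho'=\rho'_0\boxtimes\rho'_+$ of $J'/J'^1$ *match* if
$$\rho'_+\cong\rho_+^\vee\qquad\text{and}\qquad\rho_0\boxtimes\rho_0'\subset\bar\omega_0 .$$
Write $(\kappa\otimes\rho)_\xi$ for the genuine representation of $\widehat J$ whose pull-back by $\xi$ is $\kappa\otimes\rho$.

**Theorem B.** *Let $\pi,\pi'$ be any irreducible representations that correspond. Suppose $\pi$ contains $\theta$, and let $\lambda$ be an irreducible $\widehat J$-submodule of $\pi^\theta$. Then there are an adapted pair and matching $\rho,\rho'$ such that $\lambda\cong(\kappa\otimes\rho)_\xi$ and $\pi'$ contains $(\kappa'\otimes\rho')_\xi$.*

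In particular $V_\beta$ embeds in $V'$ and $\pi'$ contains $\theta'$. By (W3) and (T3) below, the theorem applies to every corresponding pair, after exchanging $G$ and $G'$ if necessary.

If $\rho$ is cuspidal in the sense of §2.3, we call $(\kappa\otimes\rho)_\xi$ a *cuspidal type*. This notion does not depend on the splitting, since two splittings differ by a quadratic character.

**Theorem C.**

*(a) The irreducible genuine supercuspidal representations of $\widehat G$ are exactly the representations compactly induced from cuspidal types. This includes $\widehat G=\mathrm{Mp}_{2n}(F)$.*

*(b) Given a datum, an adapted pair and matching cuspidal $\rho,\rho'$, the representations*
$$\pi=\text{c-Ind}_{\widehat J}^{\widehat G}(\kappa\otimes\rho)_\xi,\qquad \pi'=\text{c-Ind}_{\widehat J'}^{\widehat G'}(\kappa'\otimes\rho')_\xi$$
*correspond.*

*(c) Every corresponding pair of supercuspidal representations arises in this way. One may use the datum of any cuspidal type inducing $\pi$.*

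For example, if $\beta$ is invertible, the first occurrence of $\pi$ in a Witt tower is at $V_\beta\perp V_0'$ with $V_0'$ anisotropic, and $\rho'=1\boxtimes\rho^\vee$.

As in [LM], the answer is expressed through the theta correspondence over finite fields. The case $p=2$ is not treated.

### 1.3. Method

The space $V_\beta$, the decomposition by slopes and the shifted lattice function come from [LM]. The descent in §4 is a weighted form of an argument of Howe and Waldspurger ([MVW, Ch. 5], [W]), as developed in [P2] and [LM, Appendix B]. The irreducibility argument in §6 is Stevens' [St2].

The main new step is to compare $G$ and $G'$ inside one general linear group, where their involutions agree on the relevant quotients (Lemma 3.2). This replaces the exponential map and Howe factorization. The extensions to $J$ are then identified by a determinant computation and a perturbation of $\Lambda$.

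## 2. Notation and quoted results

### 2.1. Lattice functions

Normalize $\operatorname{val}(D^\times)=\mathbb Z$. A lattice function is a decreasing left-continuous family of $\mathfrak o_D$-lattices $\Lambda(t)$, $t\in\mathbb R$, with $\Lambda(t+1)=\Lambda(t)\mathfrak p_D$. We take all jumps to be rational, so these are rescaled lattice sequences. The dual of $\Lambda$ is
$$\Lambda^\#(t)=\{v:(v,\Lambda((-t)+))\subset\mathfrak p_D\}.$$

For a map $X$ between spaces with lattice functions $\Lambda,\Lambda'$, let $\nu(X)$ be the largest $u$ with $X\Lambda(t)\subset\Lambda'(t+u)$ for all $t$. Put $A=\mathrm{End}_D(V)$ and
$$\mathfrak a_t=\{X\in A:\nu(X)\ge t\},\qquad\mathcal B_t=\{w\in W:\nu(w)\ge t\}.$$
The index $t+$ means strict inequality.

Adjoints are denoted by $*$. Thus $(wv,v')=(v,w^*v')$ and $w^{**}=-w$ for $w\in W$. For self-dual lattice functions, $*$ preserves $\nu$.

Let $\operatorname{tr}$ be the reduced trace followed by the trace down to $F$. Fix a character $\psi$ of $F$ of conductor $\mathfrak p_F$. Under $\psi(\operatorname{tr}XY)$, the annihilator of $\mathfrak a_t$ is $\mathfrak a_{(-t)+}$. For $b,g\in A$ put
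$$\psi_b(g)=\psi\big(\tfrac12\operatorname{tr}(b(g-1))\big).$$

For an automorphism $a$ of a finite $\mathbb F_p$-space $\mathsf m$, let $\operatorname{sgn}(a|\mathsf m)$ be its sign as a permutation. This equals the Legendre symbol of $\det a$. It is multiplicative in exact sequences, invariant under duality, and trivial if $a$ is symplectic.

### 2.2. The Weil representation

The form on $W$ is $\langle w_1,w_2\rangle=\operatorname{tr}(w_1^*w_2)$, and $(g,g')\cdot w=g'wg^{-1}$. Direct calculation gives
$$\psi(\tfrac12\langle g\cdot w,w\rangle)=\psi_{w^*w}(g),\qquad\psi(\tfrac12\langle g'\cdot w,w\rangle)=\psi_{-ww^*}(g').\tag{1}$$
The Heisenberg operators on $\omega$ satisfy $\tau(w_1)\tau(w_2)=\psi(\frac12\langle w_1,w_2\rangle)\tau(w_1+w_2)$.

Let $\Lambda,\Lambda'$ be self-dual. Then $\mathsf b=\mathcal B_0/\mathcal B_{0+}$ is symplectic, and the space $S_0$ of $\tau(\mathcal B_{0+})$-fixed vectors is its Heisenberg representation. Put $S_w=\tau(-w)S_0$. Then
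$$\omega=\bigoplus_{w\in W/\mathcal B_0}S_w .$$
For a lattice $L\supset\mathcal B_0$, the sum of the $S_w$ with $w\in L$ is the space fixed by $\tau(L^\perp)$, where $L^\perp$ is the annihilator of $L$. This sum therefore depends only on $L$.

We use the following facts.

**(W1)** [G]. The finite Weil representation $\bar\omega_{\mathsf b}$ is multiplicative in orthogonal sums. If $\mathsf m\subset\mathsf b$ is totally isotropic, its stabilizer acts on the $\tau(\mathsf m)$-fixed vectors by $\operatorname{sgn}(\cdot|\mathsf m)\otimes\bar\omega_{\mathsf m^\perp/\mathsf m}$.

**(W2)** [W], [LM, §2.3]. The cover has a splitting $\xi$ over the stabilizer $\mathrm{Sp}(\mathcal B_0)$ for which this group acts on $S_0$ by $\bar\omega_{\mathsf b}$.

This splitting does land in the double cover. Indeed, for a polarization splitting $\mathcal B$, the group $\mathrm{Sp}(\mathcal B_0)$ is generated by elements of the two Siegel unipotent radicals. On these, $\xi$ is the standard lift of the Schrödinger model.

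Through $\xi$ we have $kS_w=S_{k\cdot w}$. If $k\cdot w\in w+\mathcal B_0$, then $k$ acts on $S_w\cong S_0$ by
$$\psi(\tfrac12\langle k\cdot w,w\rangle)\ \tau(w-k\cdot w)\ \bar\omega_{\mathsf b}(k).\tag{2}$$

**(W3)** [MVW, Ch. 3, I], [K2]. Unless $G$ is symplectic and $\dim V'$ is odd, $\widehat G$ has a genuine character. Since $G$ has compact abelianization, we may replace the character by its prime-to-$p$ part, which is trivial on pro-$p$ subgroups.

**(W4)** [K1], [MVW, Ch. 3, IV]. If $\pi$ is supercuspidal, the maximal $\pi$-isotypic quotient of $\omega$ is $\pi\boxtimes\Theta(\pi)$, with $\Theta(\pi)$ zero or irreducible. The representation $\pi$ occurs in each Witt tower, and its first occurrence is supercuspidal.

**(W5)** Let $(\mathrm U(\ell),\mathrm U(\ell'))$ be a dual pair over a finite field. Let $\mathsf x\subset\ell'$ be totally isotropic, and let $\mathsf U$ be the unipotent radical of its stabilizer. A cuspidal representation of $\mathrm U(\ell)$ that occurs in the $\mathsf U$-fixed vectors of $\bar\omega$ occurs in the $\tau(\mathrm{Hom}(\ell,\mathsf x))$-fixed vectors. This is because the other terms of Kudla's filtration [MVW, Ch. 3, IV.5] are induced from stabilizers of nonzero totally isotropic subspaces of $\ell$.

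### 2.3. Semisimple characters

We follow [St1, §3], with real indices. A stratum $[\Lambda,m,\beta]$, $m\ge0$, is *semisimple* if it is a direct sum of simple or null strata on blocks $V^i$, and no sum of two distinct blocks is equivalent to a simple or null stratum. Equivalence means congruence modulo $\mathfrak a_{-m}$. On a non-null block, $\beta$ generates a field normalizing the lattice function and has valuation $<-m$.

Let $E$ be the algebra generated by $\beta$ over the centre of $D$, and let $B$ be its centralizer in $A$.

Suppose first that $D$ is commutative. For $\beta=0$, put $\mathfrak H=\mathfrak J=\mathfrak a_0$; the only semisimple character is the trivial one. For $\beta\ne0$, let $c$ be the least number for which $[\Lambda,c,\beta]$ is not semisimple. This stratum is equivalent to a semisimple stratum $[\Lambda,c,\gamma]$. One may choose $\gamma$ to preserve the blocks, and any given finer $E$-stable splitting of $\Lambda$. Put
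$$\mathfrak H(\beta)=B\cap\mathfrak a_0+\mathfrak H(\gamma)\cap\mathfrak a_{(c/2)+},\qquad\mathfrak J(\beta)=B\cap\mathfrak a_0+\mathfrak J(\gamma)\cap\mathfrak a_{c/2}.\tag{3}$$

For $0\le m<c$, the set $\mathcal C(\Lambda,m,\beta)$ consists of the characters of $1+\mathfrak H\cap\mathfrak a_{m+}$ satisfying two conditions:

* **(C1)** the restriction to each $\mathrm{GL}(V^i)$ is a simple character, trivial if the block is null;
* **(C2)** for $m'=\max(m,c/2)$, the restriction to $1+\mathfrak H\cap\mathfrak a_{m'+}$ is $\vartheta\psi_{\beta-\gamma}$ with $\vartheta\in\mathcal C(\Lambda,m',\gamma)$.

For quaternionic $D$, one extends scalars to an unramified splitting field. The orders are then obtained by intersection with $A$, and the characters by restriction [Sk1].

Put $\tilde H^1=1+\mathfrak H\cap\mathfrak a_{0+}$ and $\tilde J^1=1+\mathfrak J\cap\mathfrak a_{0+}$. The group $\mathfrak J^\times$ normalizes $\tilde H^1$ and fixes every $\tilde\theta\in\mathcal C(\Lambda,0,\beta)$.

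In a *datum*, $\Lambda$ is self-dual, $\beta^*=-\beta$, and $\theta$ is the restriction to $H^1=\tilde H^1\cap G$ of a character $\tilde\theta\in\mathcal C(\Lambda,0,\beta)$ fixed by $\sigma(g)=(g^*)^{-1}$. The character $\theta$ determines $\tilde\theta$. Put
$$J^1=\tilde J^1\cap G,\quad J=\mathfrak J^\times\cap G,\quad G_\beta=B\cap G,\quad P=G_\beta\cap\mathfrak a_0^\times,\quad P^1=G_\beta\cap(1+\mathfrak a_{0+}).$$
Then $J=PJ^1$. The quotient $J/J^1=P/P^1$ is a product of finite general linear groups and isometry groups of finite classical spaces.

We call an irreducible representation $\rho$ of $J/J^1$ *cuspidal* if there is no general linear factor, and $\rho$ has no nonzero vector fixed by the unipotent radical of the stabilizer of a nonzero totally isotropic subspace. This excludes factors $\mathrm O(1,1)$. It forces $G_\beta$ to have compact centre and $\Lambda$ to be a vertex of its building.

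The next two statements are in [St2, §3] and [KS], and in [Sk2], [Sk3] for quaternionic $D$.

**(T1)** The form $\theta([x,y])$ makes $J^1/H^1$ a symplectic $\mathbb F_p$-space. The unique irreducible representation $\eta$ of $J^1$ containing $\theta$ has dimension $[J^1:H^1]^{1/2}$. Its intertwining set in $G$ is $J^1G_\beta J^1$, and the nonzero intertwining spaces have dimension one.

**(T2)** Let $\Upsilon$ be a self-dual $\mathfrak o_E$-lattice function with $\mathfrak a_0(\Upsilon)\subset\mathfrak a_0(\Lambda)$. There is a unique $\tilde\theta_\Upsilon\in\mathcal C(\Upsilon,0,\beta)$ agreeing with $\tilde\theta$ where both are defined. It is called the *transfer*, and it gives a datum.

The representation $\eta$ has a unique extension $\eta^\dagger$ to $J^\dagger=P^1_\Upsilon J^1$ such that $\eta^\dagger$ and $\eta_\Upsilon$ induce the same irreducible representation of $G\cap(1+\mathfrak a_{0+}(\Upsilon))$. It depends only on $B\cap\mathfrak a_0(\Upsilon)$, and all of $G_\beta$ intertwines it.

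Call $\Upsilon$ *generic* if the order $B\cap\mathfrak a_0(\Upsilon)$ is as small as possible. These orders are all conjugate under $P$, and $J^\dagger$ is then a Sylow pro-$p$ subgroup of $J$.

For generic $\Upsilon$, the representation $\eta^\dagger$ extends to $J$ (compare [St2, Theorem 4.1]). Indeed, the obstruction to extending $\eta$ is killed by $\dim\eta$ and vanishes on $J^\dagger$, so $\eta$ extends. An extension restricts to $\eta^\dagger\otimes\phi$, where the character $\phi$ of $J^\dagger/J^1$ is intertwined by all of $J/J^1$. By the stable element theorem, $\phi$ extends to $J/J^1$.

Two extensions of $\eta^\dagger$ differ by a character of order prime to $p$, and $\dim\eta$ is a power of $p$. So we can use the normalization of [BHS]:

> $\kappa$ is the unique extension of $\eta^\dagger$ to $J$ whose determinant has $p$-power order.

**(T3)** Every irreducible representation of $G$ contains the character $\theta$ of some datum [D], [Sk3]. Every irreducible supercuspidal representation contains $\kappa\otimes\rho$ for some datum and some cuspidal $\rho$ [St2, §7], [MS, Appendix A], [Sk3, Theorem 1.1].

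These sources allow any extension of $\eta^\dagger$, which does not affect cuspidality. For $\mathrm O(V)$, apply them to a constituent of the restriction to $\mathrm{SO}(V)$.

Say that $\Upsilon$ is *near* $\Lambda$ if it is obtained by translating the summands of a fixed $E$-stable splitting of $\Lambda$ by sufficiently small amounts. Any apartment of $G_\beta$ through $\Lambda$ contains generic $\Upsilon$ near $\Lambda$.

**Lemma 2.1.** *If $\Upsilon$ is near $\Lambda$, then $\tilde H^1\subset\tilde H^1_\Upsilon$ and $J^1_\Upsilon\subset J^\dagger$. Moreover, $\eta^\dagger$ is the only irreducible representation of $J^\dagger$ containing $\theta_\Upsilon$.*

*Proof.* Choose the successive approximations $\gamma$ to preserve the splitting. They serve for $\Upsilon$ too, since semisimplicity does not depend on the lattice function normalized by the element [St1, §3.1]. For any finite set of numbers $t$ and $\Upsilon$ near enough,
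$$\mathfrak a_{t+}(\Lambda)\subset\mathfrak a_{t+}(\Upsilon)\subset\mathfrak a_t(\Upsilon)\subset\mathfrak a_t(\Lambda).$$
Hence (3) gives $\tilde H^1\subset\tilde H^1_\Upsilon$ and $J^1_\Upsilon\subset J\cap(1+\mathfrak a_{0+}(\Upsilon))=J^\dagger$.

By (T2), $\zeta=\mathrm{Ind}_{J^1_\Upsilon}^{J^\dagger}\eta_\Upsilon$ is irreducible. So it is the only irreducible representation of $J^\dagger$ containing $\theta_\Upsilon$. Also by (T2), some element of $G\cap(1+\mathfrak a_{0+}(\Upsilon))$ intertwines $\zeta$ with $\eta^\dagger$. Both are $\theta$-isotypic, so this element lies in $J^\dagger$ by (T1). Thus $\zeta\cong\eta^\dagger$. ∎

## 3. Lifting a datum

Let $[\Lambda,m,\beta]$ be semisimple. For $s>0$, let $V_s$ be the sum of the blocks on which $\beta$ has valuation $-2s$, and let $V_0=\ker\beta$. Write $X_{rs}:V_s\to V_r$ for the components of $X\in A$. Put
$$\mathfrak n=\{X:\nu(X_{rs})>\max(r,s)\ \text{for all }r,s\},$$
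$$\mathfrak q=\{X\in\mathfrak a_{0+}:\nu(X_{rs})\ge\max(r,s)\ \text{for all }r,s\}.$$
Then $\mathfrak q^2\subset\mathfrak n$, and the $(r,s)$-component of $\mathfrak n^2$ has valuation $>r+s$. In particular $\psi_\beta$ is a character of $1+\mathfrak n$.

A *modification* $[\Lambda^\natural,m,\beta^\natural]$ of the stratum is obtained by translating each $\Lambda_s$ with $s>0$, and replacing $(V_0,\Lambda_0)$ by any space with a lattice function. The old or new null space may be zero.

**Lemma 3.1.** *Put $\tilde H_s=\tilde H^1\cap\mathrm{GL}(V_s)$ and $\tilde J_s=\tilde J^1\cap\mathrm{GL}(V_s)$.*

*(a) We have $\tilde H^1=(1+\mathfrak n)\prod_{s>0}\tilde H_s$ and $\tilde J^1=(1+\mathfrak q)\prod_{s>0}\tilde J_s$. Every $\tilde\theta\in\mathcal C(\Lambda,m,\beta)$ equals $\psi_\beta$ on $1+\mathfrak n\cap\mathfrak a_{m+}$.*

*(b) A modification is semisimple and has the same groups $\tilde H_s,\tilde J_s$ for $s>0$. For each $\tilde\theta$ there is a unique $\tilde\theta^\natural\in\mathcal C(\Lambda^\natural,m,\beta^\natural)$ with the same restrictions to the groups $\mathrm{GL}(V_s)$, $s>0$.*

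*Proof.* A sum of two blocks of different slopes is never equivalent to a simple or null stratum. Two blocks of the same slope are translated by the same amount. So modification preserves semisimplicity at every level, and preserves $c$.

For the remaining claims, extension of scalars reduces us to commutative $D$. We use induction along (3). The case $\beta=0$ is trivial.

Every positive slope satisfies $2s\ge c$. If $2s>c$, then $\gamma$ has slope $s$ on $V_s$, because $\gamma\equiv\beta$ modulo $\mathfrak a_{-c}$. If $2s\le c$, then $\nu(\gamma|V_s)\ge-c$. This forces $\gamma|V_s=0$, since $[\Lambda,c,\gamma]$ is semisimple. Thus
$$\ker\gamma=V_0\oplus V_{c/2},$$
and the other slope spaces of $\gamma$ and $\beta$ agree.

It follows that $\mathfrak n(\beta)\subset\mathfrak n(\gamma)$. Outside the $(0,0)$-component, $\mathfrak n(\beta)$ agrees with $\mathfrak n(\gamma)\cap\mathfrak a_{(c/2)+}$, and $\mathfrak q(\beta)$ agrees with $\mathfrak q(\gamma)\cap\mathfrak a_{c/2}$. The algebra $B$ is block diagonal and contains $\mathrm{End}(V_0)$. So (3) and induction give the factorizations in (a).

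By (C2) and induction, $\tilde\theta=\psi_\gamma\psi_{\beta-\gamma}=\psi_\beta$ on $1+\mathfrak n\cap\mathfrak a_{m'+}$. Both characters are trivial on $1+\mathfrak a_{m+}(\Lambda_0)$. These two groups generate $1+\mathfrak n\cap\mathfrak a_{m+}$, which proves (a).

The same modification of $\gamma$ gives an approximation $\gamma^\natural$ of $\beta^\natural$. By (3) and induction, the groups $\tilde H_s,\tilde J_s$ are unchanged.

Define $\tilde\theta^\natural$ to be $\tilde\theta$ on each $\tilde H_s\cap(1+\mathfrak a_{m+})$, and $\psi_{\beta^\natural}$ on $1+\mathfrak n^\natural\cap\mathfrak a_{m+}$. The latter character depends only on the diagonal components of positive slope, where it agrees with $\tilde\theta$. It is therefore normalized by the $\tilde H_s$, and the two prescriptions define a character.

Condition (C1) is clear. Condition (C2) holds with $\vartheta^\natural$. On the diagonal factors this is (C2) for $\tilde\theta$; note that $\vartheta$ and $\vartheta^\natural$ are both trivial on the factor for $V_{c/2}$. On $1+\mathfrak n^\natural\cap\mathfrak a_{m'+}$ it is part (a) for $\vartheta^\natural$. Uniqueness follows from (a). ∎

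Now fix a datum and an adapted pair. The involution $*$ preserves slopes, so the $V_s$ are mutually orthogonal. The identity $(wv_1,wv_2)=(v_1,\beta v_2)$ shows that $\Lambda'$ is self-dual.

The element $\beta'=-ww^*$ is $-w\beta w^{-1}$ on $wV_+$ and zero on $V_0'$. Thus $w$ identifies $[\Lambda',0,-\beta']$ with a modification of $[\Lambda,0,\beta]$. Define
$$\tilde\theta'=(\tilde\theta^\natural)^{-1}\in\mathcal C(\Lambda',0,\beta').$$
Explicitly, $\tilde\theta'(wyw^{-1})=\tilde\theta(y)^{-1}$ for $y\in\tilde H_s$, and $\tilde\theta'=\psi_{\beta'}$ on $1+\mathfrak n'$.

Put $N=G\cap(1+\mathfrak n)$ and $Q=G\cap(1+\mathfrak q)$, and define $N',Q'$ likewise. We have
$$w\mathfrak n,\ \mathfrak n'w\subset\mathcal B_{0+},\qquad w\mathfrak q,\ \mathfrak q'w\subset\mathcal B_0.$$
So $Q$ and $Q'$ fix $w+\mathcal B_0$. By (1) and (2), $N$ and $N'$ act on $S_w$ by $\psi_\beta$ and $\psi_{\beta'}$. Let $e_\theta$ be the projector onto $\omega^\theta$.

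**Lemma 3.2.**

*(a) The character $\tilde\theta'$ is $\sigma'$-invariant, so it defines a datum $(\Lambda',\beta',\theta')$.*

*(b) There are natural isomorphisms $H^1/N\cong H'^1/N'$ and $J^1/Q\cong J'^1/Q'$. If the classes of $j\in J^1$ and $j'\in J'^1$ agree under the second, then $(j,j')$ fixes $w+\mathcal B_0$.*

*(c) The group $H'^1$ acts on $e_\theta S_w$ by $\theta'$.*

*Proof.* Work in $\mathrm{GL}(V_s)$ for one $s>0$, and put $U_t=1+\mathfrak a_t(\Lambda_s)$.

An element $j\in\tilde J_s$ fixes $\tilde\theta|U_{s+}=\psi_\beta$. Hence $j^{-1}\beta j-\beta\in\mathfrak a_{-s}$, that is,
$$\beta^{-1}j^{-1}\beta j\in U_s.$$

Let $h\in\tilde H_s$ and $u=1+x\in U_s$. Since $u$ fixes $\tilde\theta$, we have $\tilde\theta(huh^{-1}u^{-1})=1$. This commutator lies in $U_{s+}$ and is congruent to $1+hxh^{-1}-x$ modulo $\mathfrak a_{(2s)+}$. As $x$ is arbitrary, $h^{-1}\beta h-\beta\in\mathfrak a_{(-s)+}$. Therefore
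$$\beta^{-1}h^{-1}\beta h\in U_{s+},\qquad\tilde\theta(\beta^{-1}h^{-1}\beta h)=\psi(\tfrac12\operatorname{tr}(h^{-1}\beta h-\beta))=1.$$
So conjugation by $\beta$ preserves $\tilde H_s$, $\tilde J_s$ and $\tilde\theta|\tilde H_s$, and acts trivially on $\tilde H_s/U_{s+}$ and $\tilde J_s/U_s$.

Transported by $w$, the involution $\sigma'$ becomes $y\mapsto\beta^{-1}\sigma(y)\beta$. Since $\psi_{\beta'}$ is $\sigma'$-invariant on $1+\mathfrak n'$, this proves (a). It also shows that $\sigma$ and $\sigma'$ agree on the two quotients.

Taking fixed points of an involution is exact on pro-$p$ groups. By Lemma 3.1,
$$H^1/N=\prod_{s>0}(\tilde H_s/U_{s+})^\sigma=H'^1/N',\qquad J^1/Q=\prod_{s>0}(\tilde J_s/U_s)^\sigma=J'^1/Q'.$$
All classes have block diagonal representatives that are trivial on the null space. For such representatives $j$ and $j'=wyw^{-1}$ of the same class, $yj^{-1}\in\prod U_s$. Thus $(j,j')\cdot w=wyj^{-1}\in w+\mathcal B_0$, proving (b).

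Similarly, let $h$ and $h'=wyw^{-1}$ be such representatives of one class in $H^1/N$. Then $(h,h')\cdot w\in w+\mathcal B_{0+}$, and
$$\langle h'wh^{-1},w\rangle=\operatorname{tr}(hw^*h'^{-1}w)=\operatorname{tr}(\beta y^{-1}h).$$
By (2), $(h,h')$ acts on $S_w$ by the scalar
$$\psi_\beta(y^{-1}h)=\tilde\theta(y^{-1}h)=\theta(h)\theta'(h').$$
Hence $h'$ acts on $e_\theta S_w$ by $\theta'(h')$. The same holds for elements of $N'$, which proves (c). ∎

Put $K=J\times J'$ and $K^1=J^1\times J'^1$. Let $\xi$ be the splitting (W2) for $\Lambda,\Lambda'$. Define
$$\mathcal X(w,\Lambda')=e_\theta\,\mathbb C[K]\,S_w .$$

The space $\mathsf b$ is the orthogonal sum of components $\mathsf b_{rs}$, coming from maps $V_s\to V'_r$, where $V'_r=wV_r$ for $r>0$. Write $\mathsf b=\mathsf b_{00}\perp\mathsf b_+$, and define $\bar\omega_0=\bar\omega_{\mathsf b_{00}}$. With $\ell_t=\Lambda_0(t)/\Lambda_0(t+)$, and $\ell'_t$ defined likewise,
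$$\mathsf b_{00}=\bigoplus_{t\in\mathbb R/\mathbb Z}\mathrm{Hom}(\ell_t,\ell'_t).$$
When $\mathsf G_0$ has no general linear factor, only $t=0,\frac12$ contribute. Then $\bar\omega_0$ is the product of the Weil representations of two finite dual pairs.

## 4. Proof of Theorem A(a)

Since $N\subset H^1$ and $\theta|N=\psi_\beta$, it suffices to prove the following and apply $e_\theta$.

**Proposition 4.1.** *The $\psi_\beta$-eigenspace of $N$ in $\omega$ is the sum of the spaces $S_w$ attached to adapted pairs $(w,\Lambda')$.*

*Proof.* We may assume $V\ne0$. Let $e_N$ be the projector onto this eigenspace. Choose $\delta=1/(2e)$, with $e$ a positive integer, so that the slopes and the jumps of $\Lambda$ lie in $2\delta\mathbb Z$. Then $\nu$ takes values in $2\delta\mathbb Z$ on $A\setminus\{0\}$.

Write $w_s=w|V_s$. For $u\in\delta\mathbb Z_{\ge0}$, let $\Omega_u$ be the set of pairs $(w,\Lambda')$ such that $\Lambda'$ is self-dual with jumps in $\delta\mathbb Z$, and
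$$\nu(w_s)\ge-s-u\quad\text{for all slopes }s\ge0.$$
This condition depends only on $w+\mathcal B_0$. The spaces $S_w$ attached to pairs in $\bigcup_u\Omega_u$ span $\omega$.

**Step 1: descent to $\Omega_0$.** Let $u>0$ and $(w,\Lambda')\in\Omega_u$, with $e_NS_w\ne0$. We show that $S_w$ lies in a sum of spaces attached to $\Omega_{u-\delta}$.

Put $\mathfrak k=\{X:\nu(X_{rs})\ge r+s+2u\}\subset\mathfrak n$. The character $\psi_\beta$ is trivial on $G\cap(1+\mathfrak k)$. Since $w\mathfrak k\subset\mathcal B_{0+}$, this group acts on $S_w$ by $\psi_{w^*w}$. So $\psi_{w^*w}$ is trivial on it too.

For skew $X\in\mathfrak k$, the Cayley transform $(1+X/2)(1-X/2)^{-1}$ lies in $G\cap(1+X+\mathfrak k^2)$, and $w^*w$ annihilates $\mathfrak k^2$. Thus $w^*w$ annihilates the skew elements of $\mathfrak k$. Being skew, it annihilates all of $\mathfrak k$. Hence
$$\nu(w_r^*w_s)>-r-s-2u.$$
As $u>0$, the same inequality holds for $x_r^*y_s$ with any $x,y\in w+\mathcal B_0$. By the choice of $\delta$,
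$$\nu(x_r^*y_s)\ge-r-s-2(u-\delta).$$
Consequently the lattice function
$$M(t)=\sum_{x\in w+\mathcal B_0}\ \sum_s\ x\,\Lambda_s(t+s+u-\delta)$$
on $V'$ satisfies $M\subset M^\#$. Its jumps lie in $\delta\mathbb Z$.

There is a self-dual $\Lambda''\supset M$ with jumps in $\delta\mathbb Z$. To see this, take the midpoint of $M$ and $M^\#$ in the building of $\mathrm{GL}(V')$. It is self-dual and contains $M$. In a Witt basis splitting it, the hyperbolic pairs have valuations $a_i,-a_i$, and the anisotropic vectors have valuations in $\frac12\mathbb Z$. Round each $a_i$ down to $\delta\mathbb Z$, and so each $-a_i$ up. This does not shrink the lattices indexed by $\delta\mathbb Z$, so the result still contains $M$.

Let $L$ be the lattice of all $x$ with $(x,\Lambda'')\in\Omega_{u-\delta}$. It contains $w+\mathcal B_0$. It also contains the lattices $\mathcal B_0$ formed with both $\Lambda'$ and $\Lambda''$. By §2.2, $S_w$ lies in the sum of the spaces attached to the pairs $(x,\Lambda'')$, $x\in L$.

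By descending induction, $e_N\omega$ is the sum of the $e_NS_w$ with $(w,\Lambda')\in\Omega_0$.

**Step 2: normal form.** Let $(w,\Lambda')\in\Omega_0$ with $e_NS_w\ne0$. Now $w\mathfrak n\subset\mathcal B_{0+}$, so $N$ acts on $S_w$ by $\psi_{w^*w}$. This character must equal $\psi_\beta$, and $e_NS_w=S_w$. Since $w^*w-\beta$ annihilates $\mathfrak n^2$, the Cayley argument gives
$$\nu\big((w^*w-\beta)_{rs}\big)\ge-\max(r,s).\tag{4}$$
This holds for every representative of $w+\mathcal B_0$.

We change the representative. First replace $w_0$ by $0$. Then treat the positive slopes $s$ in decreasing order, as follows.

Put $\beta_s=\beta|V_s$ and write $w_s^*w_s=\beta_s(1+y)$. Then $y^*\beta_s=\beta_sy$, and $\nu(y)\ge s$ by (4). Replace $w_s$ by $w_s(1+y)^{-1/2}$; the binomial series is integral because $p$ is odd. Now $w_s^*w_s=\beta_s$. Next, for $0<r<s$, replace $w_r$ by
$$w_r-w_s\beta_s^{-1}w_s^*w_r .$$
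Now $w_s^*w_r=0$. By (4), all these changes lie in $\mathcal B_0$. Later steps preserve the relations already obtained.

We arrive at $w^*w=\beta$ and $wV_0=0$. The orthogonal projector $w_s\beta_s^{-1}w_s^*$ onto $wV_s$ has valuation $\ge0$, so these projectors split $\Lambda'$. Finally $\nu(w_s)\ge-s$, and the inverse $\beta_s^{-1}w_s^*$ of $w_s$ has valuation $\ge s$. Hence $\Lambda'_s(t)=w\Lambda_s(t+s)$, and the pair is adapted. ∎

## 5. Proof of Theorem A(b)

### 5.1. An induced representation

Write $P=P_0\times P_+$. An automorphism of $V_+$ commuting with $\beta$ preserves the form of $V$ if and only if it preserves the form of $V_\beta$. So $P'_+=wP_+w^{-1}$. Put
$$\Delta=\{(g,g')\in P\times P':g'w=wg\}\cong P_0\times P_0'\times P_+ .$$

Let $\Sigma$ be the stabilizer of $w+\mathcal B_0$ in $K^1$. By Lemma 3.2(b), $K^1=J^1\Sigma$, and so $K=J\Delta\Sigma$.

A block diagonal $g\in J$ fixes $w+\mathcal B_0$ if and only if $\nu(g_{ss}-1)\ge s$ for all $s>0$. By Lemma 3.1(a), the stabilizer of $w+\mathcal B_0$ in $J$ is therefore $P_0Q$. Hence $J^1\cap\Sigma=Q$, and the stabilizer in $K$ is $\Delta\Sigma$.

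For $(g,g')\in K^1$, the $(0,0)$-component of $g'wg^{-1}$ is $\sum_{s>0}g'_{0s}w_s(g^{-1})_{s0}$. Each term has valuation at least $s-s+s>0$. So (2) and (W1) give
$$S_w\cong T\otimes\bar\omega_0$$
as a $\Delta\Sigma$-module. Here $T$ is the Heisenberg representation of $\mathsf b_+$, on which $\Delta$ acts by $\bar\omega_{\mathsf b_+}$. Put $Y=e_\theta\,\mathrm{Ind}_{\Delta\Sigma}^{\Delta K^1}T$. Then
$$\mathcal X(w,\Lambda')\cong\big(\mathrm{Ind}_{\Delta K^1}^KY\big)\otimes\bar\omega_0.\tag{5}$$
Since $\mathrm{Ind}_{\Delta K^1}^K1=\mathbb C[\mathsf G_+]$, it remains to prove that $Y$ is the restriction of $\kappa\boxtimes\kappa'$.

### 5.2. The restriction to $K^1$

Since $\mathfrak q^2\subset\mathfrak n$, the group $Q/N$ is the skew part of $\mathfrak q/\mathfrak n$. Put $\mathsf M_s=\mathfrak a_s(\Lambda_s)/\mathfrak a_{s+}(\Lambda_s)$, and let $\mathsf M_s^\pm$ be the eigenspaces of $*$. Multiplication by $w$ gives $\mathsf M_s\cong\mathsf b_{ss}$, and $\Delta$-equivariant isomorphisms
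$$Q/N\cong\bigoplus_{r>s}\mathsf b_{rs}\oplus\bigoplus_{s>0}\mathsf M_s^-,\qquad Q'/N'\cong\bigoplus_{r<s}\mathsf b_{rs}\oplus\bigoplus_{s>0}(\mathsf M'_s)^-.\tag{6}$$

The map $X'\mapsto w^*X'w$ identifies $(\mathsf M'_s)^-$ with the symmetric part of $\mathfrak a_{-s}(\Lambda_s)/\mathfrak a_{(-s)+}(\Lambda_s)$, which is dual to $\mathsf M_s^+$. Therefore
$$|\mathsf b_+|=[Q:N]\,[Q':N'].\tag{7}$$

The map $q\mapsto b_q=w(q-1)$ embeds $Q/N$ in $\mathsf b_+$. By (2), $q$ acts on $T$ by $\psi_\beta(q)\tau(b_q)$. Let $\mathsf u$ be the image of $Q\cap H^1$.

A commutator of two elements of $Q\cap H^1$ lies in $N$ and is killed by $\theta$, so it acts trivially on $T$. Thus $\mathsf u$ is isotropic for $\psi\langle\,,\rangle$. The $\theta$-eigenspace $Z$ of $Q\cap H^1$ in $T$ is then an eigenspace of $\tau(\mathsf u)$. It is $\Delta$-stable and has dimension $|\mathsf b_+|^{1/2}/|\mathsf u|$.

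Let $H^1$ act on $Z$ by $\theta$. Since $K^1=J^1\Sigma$, evaluation at the identity gives
$$Y\cong\mathrm{Ind}_{\Delta\ltimes QH^1}^{\Delta\ltimes J^1}Z.\tag{8}$$

By Lemma 3.2(b), the number
$$d=\frac{[J^1:H^1]}{[Q:N]}=\frac{[J^1:Q]}{[H^1:N]}$$
is the same for $G$ and $G'$. By (7) and (8),
$$\dim Y=d\,|\mathsf b_+|^{1/2}=[J^1:H^1]^{1/2}\,[J'^1:H'^1]^{1/2}.$$
By Lemma 3.2(c), $Y$ is $\theta\boxtimes\theta'$-isotypic. Hence $Y|K^1\cong\eta\boxtimes\eta'$. In particular $e_\theta S_w\ne0$. Also
$$Y\cong(\kappa\boxtimes\kappa')\otimes\chi$$
for a character $\chi$ of the finite group $\Delta K^1/K^1$. We show that $\chi=1$.

### 5.3. Elements of order prime to $p$

The next lemma extends the triviality of the sign character in [LM, §6].

**Lemma 5.1.** *For $g\in P$ and $s>0$, we have $\operatorname{sgn}(g|\mathsf M_s^-)=1$.*

*Proof.* Let $\mathsf A$ be the quotient of $B\cap\mathfrak a_0(\Lambda_s)$ by its radical. It is a semisimple $\mathbb F_p$-algebra with involution, and $\mathsf M_s$ is an $\mathsf A$-bimodule. The isomorphism $\mathsf M_s\cong\mathsf b_{ss}$, followed by the trace to $\mathbb F_p$, gives a symplectic form on $\mathsf M_s$ with
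$$\langle aXb,X'\rangle=\langle X,a^*X'b^*\rangle\qquad(a,b\in\mathsf A).$$

Let $\mathbf G$ be the algebraic group over $\mathbb F_p$ defined in $\mathsf A$ by $gg^*=1$. Let $f(g)$ be the determinant of conjugation by $g$ on $\mathsf M_s^-$. We must show that $f$ takes square values on $\mathbf G(\mathbb F_p)$.

Let $g\in\mathbf G(\overline{\mathbb F}_p)$ with $g^2=1$. The idempotents $e_\pm=(1\pm g)/2$ are self-adjoint. After extension of scalars, the $(-1)$-eigenspace of $g$ on $\mathsf M_s^-$ is isomorphic to $e_+\mathsf M_se_-$. This is an orthogonal summand of a symplectic space, so it has even dimension. Thus $f(g)=1$.

On an $\mathbb F_p$-torus of $\mathbf G$, the character $f$ therefore factors through the squaring isogeny. So it is the square of a character defined over $\mathbb F_p$, and it takes square values on rational points.

Finally, $\mathbf G(\mathbb F_p)$ is a product of finite classical groups. It is generated by rational points of tori, unipotent elements and reflections. The lemma follows. ∎

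Let $a\in\Delta$ have finite order prime to $p$. Suppose $a$ normalizes pro-$p$ groups $C\lhd C_1$ with $C_1/C$ finite and elementary abelian. Let $R$ be a representation of $\langle a\rangle\ltimes C$ of odd dimension. Then
$$\det\big(a\,\big|\,\mathrm{Ind}_{\langle a\rangle\ltimes C}^{\langle a\rangle\ltimes C_1}R\big)=\operatorname{sgn}(a|C_1/C)\,\det(a|R)^{[C_1:C]}.\tag{9}$$
Indeed, the transfer formula for the determinant of an induced representation gives (9) up to a value of $\det R$ on $C$. That value has $p$-power order, while both sides of (9) have order prime to $p$.

We have $\det(a|T)=1$, because $\mathrm{Sp}(\mathsf b_+)$ is generated by elements of order $p$. The representation $T$ is induced from $Z$, regarded as a module for the Heisenberg group of $\mathsf u^\perp$. The quotient $\mathsf b_+/\mathsf u^\perp$ is dual to $\mathsf u$. So (9) gives $\det(a|Z)=\operatorname{sgn}(a|\mathsf u)$.

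Apply (9) to (8). Since $J^1/H^1$ is symplectic,
$$\det(a|Y)=\operatorname{sgn}(a|J^1/QH^1)\operatorname{sgn}(a|\mathsf u)=\operatorname{sgn}(a|QH^1/H^1)\operatorname{sgn}(a|\mathsf u)=\operatorname{sgn}(a|Q/N).$$
Each $\mathsf b_{rs}$ is symplectic. By (6) and Lemma 5.1, $\det(a|Y)=1$.

Also $\det(a|\kappa\boxtimes\kappa')=1$, by the definition of $\kappa$ and $\kappa'$. Hence $\chi(a)^{\dim Y}=1$, and so $\chi(a)=1$. Every element of $\Delta K^1/K^1$ of order prime to $p$ lifts to such an $a$.

### 5.4. Elements of $p$-power order

This step matters only for factors $\mathrm{Sp}_2(\mathbb F_3)$, but the proof is uniform.

Choose generic $\Upsilon$ near $\Lambda$ and generic $\Upsilon'_0$ near $\Lambda_0'$. They define an adapted pair $(w,\Upsilon')$ for the datum $(\Upsilon,\beta,\theta_\Upsilon)$, with $\Upsilon'$ generic and near $\Lambda'$. By Lemma 2.1 and the explicit formula in §3, the lift of $\tilde\theta_\Upsilon$ extends $\tilde\theta'$. So it is the transfer $\tilde\theta'_{\Upsilon'}$.

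Let $\mathcal B^\Upsilon$ and $S_w^\Upsilon$ be formed with $\Upsilon,\Upsilon'$. We may assume
$$\mathcal B_{0+}\subset\mathcal B^\Upsilon_{0+}\subset\mathcal B^\Upsilon_0\subset\mathcal B_0.$$
Let $\mathsf m$ be the $(0,0)$-component of $\mathcal B^\Upsilon_{0+}/\mathcal B_{0+}$, and let $\bar\omega_0^{\mathsf m}$ be the space of $\tau(\mathsf m)$-fixed vectors. Then
$$S^\Upsilon_w\subset T\otimes\bar\omega_0^{\mathsf m}\subset S_w .$$
The pro-$p$ group $K^\dagger=J^\dagger\times J'^\dagger$ acts trivially on $\mathsf m^\perp/\mathsf m$. By (W1) it acts trivially on $\bar\omega_0^{\mathsf m}$.

By (5), the $\theta$-isotypic part of $\mathbb C[K^\dagger]S^\Upsilon_w$ therefore lies in a multiple of
$$(\eta^\dagger\boxtimes\eta'^\dagger)\otimes\mathrm{Ind}_{(\Delta\cap K^\dagger)K^1}^{K^\dagger}\chi .\tag{10}$$
This isotypic part contains $e_{\theta_\Upsilon}S_w^\Upsilon$. By §5.2 and Lemma 3.2(c), applied to $\Upsilon$, that space is nonzero and $\theta_\Upsilon\boxtimes\theta'_{\Upsilon'}$-isotypic.

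By Lemma 2.1, the representation (10) contains $\eta^\dagger\boxtimes\eta'^\dagger$. Since $\eta\boxtimes\eta'$ is irreducible, the induced representation in (10) has a nonzero fixed vector. So $\chi$ is trivial on $\Delta\cap K^\dagger$, whose image is a Sylow $p$-subgroup of $\Delta K^1/K^1$.

Together with §5.3 this gives $\chi=1$. Theorem A is proved. ∎

## 6. Proofs of Theorems B and C

### 6.1. Theorem B

The quotient map and a $\widehat J$-projection give a surjection $\omega^\theta\to\lambda\boxtimes\pi'$. By Theorem A(a), it is nonzero on some $\mathcal X(w,\Lambda')$. By Theorem A(b), the irreducible constituents of that space are exactly the representations $(\kappa\otimes\rho)\boxtimes(\kappa'\otimes\rho')$ with $\rho,\rho'$ matching. ∎

### 6.2. Cuspidal types induce irreducibly

Let $\lambda=(\kappa\otimes\rho)_\xi$ be a cuspidal type. If only $\widehat J$ intertwines $\lambda$, then its compact induction is irreducible and supercuspidal. By (T1), it suffices to show that no $g\in G_\beta\setminus P$ intertwines $\lambda$.

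Such a $g$ moves the vertex $\Lambda$ of the building of $G_\beta$. Put $R=P\cap{}^gP^1$. In an apartment containing $\Lambda$ and $g\Lambda$, some affine roots vanish at $\Lambda$ and are positive at $g\Lambda$. They define the unipotent radical of a proper parabolic subgroup of $P/P^1$, and the image of $R$ contains this radical. So $\rho$ has no nonzero $R$-fixed vector.

Choose a Sylow pro-$p$ subgroup $J^\dagger$ of $J$ containing $R$. Then $R\subset J^\dagger\cap{}^gJ^\dagger$. The cover splits uniquely over this intersection. So a nonzero intertwiner for $\lambda$ gives a nonzero map
$$\Phi:{}^g(\eta^\dagger\otimes\rho)\to\eta^\dagger\otimes\rho,$$
equivariant for $J^\dagger\cap{}^gJ^\dagger$.

By (T1), $\Phi=\phi\otimes\Psi$, where $\phi$ spans the intertwining space of $\eta$. By (T2), $\phi$ also intertwines $\eta^\dagger$. Hence $\Psi:{}^g\rho\to\rho$ is $R$-equivariant. But $R$ acts trivially on ${}^g\rho$, a contradiction.

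### 6.3. Theorem C(b)

By Theorem A(b), $\omega$ contains $(\kappa\otimes\rho)_\xi\boxtimes(\kappa'\otimes\rho')_\xi$. By §6.2 and Frobenius reciprocity, $\pi\boxtimes\pi'$ embeds in $\omega$. Its coefficients have compact support, so it is a direct summand. ∎

### 6.4. Theorem C(c), when $\pi$ is induced from a cuspidal type

Let $\pi$ be induced from a cuspidal type $\lambda$, and let it correspond to a supercuspidal $\pi'$. Theorem B gives an adapted pair and matching $\rho,\rho'$, with $\lambda=(\kappa\otimes\rho)_\xi$ and $(\kappa'\otimes\rho')_\xi\subset\pi'$. The representations $\rho$ and $\rho'_+$ are cuspidal. By §6.2, it suffices to prove that $\rho_0'$ is cuspidal.

Suppose it is not. Then one of the following holds.

1. The function $\Lambda'_0$ has a jump $t\notin\frac12\mathbb Z$. Put $\mathsf x=\ell_t'$.
2. For some $t\in\{0,\frac12\}$, there is a nonzero totally isotropic $\mathsf x\subset\ell'_t$ such that $\rho_0'$ has a nonzero vector fixed by the unipotent radical of its stabilizer.

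Put $\mathsf m_0=\mathrm{Hom}(\ell_t,\mathsf x)$. In both cases $\rho_0$ occurs in $\bar\omega_0^{\mathsf m_0}$. In the first case this holds because $\ell_t=0$. In the second it follows from (W5).

Using a Witt basis, lift $\mathsf x$ to a totally isotropic subspace $X\subset V_0'$, with a decomposition
$$V'=V''\perp(X\oplus X^*)$$
that splits $\Lambda'$ and has $X^*\subset V_0'$. Then $(w,\Lambda'\cap V'')$ is an adapted pair for $V''$. Denote its objects by $\omega''$, $\xi''$ and $\bar\omega_0''$.

Let $\mathbb X=\mathrm{Hom}(V,X)$, and let $\mathsf m$ be the image of $\mathcal B_0\cap\mathbb X$ in $\mathsf b$. Put $\varepsilon=\operatorname{sgn}(\cdot|\mathsf m)$, a quadratic character of $J/J^1$. Its restriction to $\mathsf G_0$ is $\operatorname{sgn}(\cdot|\mathsf m_0)$. By (W1), $\rho_0\otimes\varepsilon$ occurs in $\bar\omega_0''$. By Theorem A(b) for $V''$, the representation $\kappa\otimes\rho\otimes\varepsilon$ occurs in $\omega''\circ\xi''$.

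Let $\omega_{\mathbb X}$ be the space of $\tau(\mathbb X)$-coinvariants of $\omega$. In the mixed model, the quotient map is evaluation at $0$, and it identifies $\omega_{\mathbb X}$ with the space of $\omega''$. It maps $S_0^{\mathsf m}$ isomorphically onto $S_0''$. By (W1) and (W2), $J$ therefore acts through $\xi$ on $\omega_{\mathbb X}$ by $\varepsilon\otimes(\omega''\circ\xi'')$.

Thus the $\widehat G$-module $\omega_{\mathbb X}$ contains $\lambda$, and so it has $\pi$ as a direct summand. The unipotent radical of the stabilizer of $X$ in $G'$ acts trivially on $\omega_{\mathbb X}$. Hence $\Theta(\pi)$ has a nonzero Jacquet module. But $\Theta(\pi)=\pi'$ by (W4), and $\pi'$ is supercuspidal. This is a contradiction.

### 6.5. End of the proof of Theorem C

It remains to show that every irreducible genuine supercuspidal $\pi$ is induced from a cuspidal type.

If $\widehat G$ has a genuine character, choose one of order prime to $p$ as in (W3). Twist $\pi$ by it, apply (T3), and twist back. The twist is trivial on pro-$p$ subgroups, so $\pi$ contains a cuspidal type. Now use §6.2.

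Otherwise $\widehat G$ is a metaplectic group. By (W4), $\pi$ corresponds to a supercuspidal representation of the cover of an odd orthogonal group. That representation is induced from a cuspidal type, by the previous case. Apply §6.4 with the two groups exchanged; the map $w\mapsto w^*$ identifies the two symplectic spaces. It shows that $\pi$ is induced from a cuspidal type.

This proves (a), and §6.4 now gives (c) in general. ∎
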